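\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CAT}{\mathrm{CAT}}

\begin{document}

\title{Linear Groups of Finite Asymptotic Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group of complex matrices has finite asymptotic dimension if and only if it has finite virtual cohomological dimension, and that this happens exactly when its free abelian subgroups have bounded rank. The criterion in terms of ranks holds over every commutative ring. In particular, finitely generated subgroups of compact Lie groups, and linear groups with a finite classifying space, have finite asymptotic dimension. The proof combines the action on symmetric spaces and locally infinite buildings studied by Alperin--Shalen and Douba with a dimension bound for groups acting on $\CAT(0)$ spaces that requires neither metric properness nor cocompactness.
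\end{abstract}

\maketitle

\section{Introduction}

A metric space has \emph{asymptotic dimension} at most $k$ if, for every $r>0$, it can be covered by uniformly bounded sets of $k+1$ colors so that distinct sets of the same color are more than $r$ apart. This invariant is due to Gromov \cite{Gro}, and it gained prominence through Yu's work on the Novikov conjecture \cite{Yu}. Let $\Gamma$ be a finitely generated group of matrices over a field. Guentner--Higson--Weinberger \cite{GHW} proved that $\Gamma$ is exact. Guentner--Tessera--Yu \cite{GTY} proved that $\Gamma$ has finite decomposition complexity, and that $\asdim\Gamma$ is finite when the field has positive characteristic. The last statement fails in characteristic zero, because the subgroup $\mathbb{Z}\wr\mathbb{Z}$ of $\SL_2(\mathbb{C})$ contains free abelian groups of every rank. Our main theorem says that there is no other reason for it to fail.

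\begin{theorem}\label{main}
For a finitely generated subgroup $\Gamma$ of $\SL_n(\mathbb{C})$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\Gamma$ has finite asymptotic dimension;
\item $\Gamma$ has finite virtual cohomological dimension;
\item the ranks of the free abelian subgroups of $\Gamma$ are bounded;
\item the supremum $u(\Gamma)$ of the Hirsch lengths of the finitely generated unipotent subgroups of $\Gamma$ is finite.
\end{enumerate}
Moreover, if $A\subset\mathbb{C}$ is a finitely generated ring with $\Gamma<\SL_n(A)$, then
\[
\asdim\Gamma\le D+u(\Gamma),
\]
where $D<\infty$ depends only on $n$ and $A$.
\end{theorem}

The terminology is recalled in Section~\ref{prelim}. The equivalence of (ii) and (iv) is a theorem of Alperin--Shalen \cite{AS}; what is new is that these conditions imply (i). Every finitely generated linear group in characteristic zero embeds in some $\SL_n(\mathbb{C})$, so nothing is lost by working over $\mathbb{C}$. A compact Lie group embeds in some $\mathrm{SU}(n)$, which has no nontrivial unipotent elements. The case $u(\Gamma)=0$ therefore gives the following.

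\begin{corollary}\label{compact}
A finitely generated subgroup of $\SL_n(\mathbb{C})$ without nontrivial unipotent elements has finite asymptotic dimension. In particular, so does every finitely generated subgroup of a compact Lie group.
\end{corollary}

To our knowledge, this was open already for subgroups of $\mathrm{SU}(3)$. The equivalence of (i) and (iii) persists in greater generality.

\begin{theorem}\label{rings}
Let $\Gamma$ be a finitely generated subgroup either of $\GL_n(R)$, where $R$ is a commutative ring, or of a Lie group with finitely many components. Then $\Gamma$ has finite asymptotic dimension if and only if the ranks of its free abelian subgroups are bounded.
\end{theorem}

Sapir \cite{Sap} constructed closed aspherical manifolds whose fundamental groups have infinite asymptotic dimension. Since a group containing $\mathbb{Z}^k$ has cohomological dimension at least $k$, Theorem~\ref{rings} rules out such examples among linear groups.

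\begin{corollary}\label{typeF}
A group that has a finite classifying space and is linear over a commutative ring has finite asymptotic dimension.
\end{corollary}

Our starting point is Douba's construction \cite{Dou}, based on \cite{AS}, of an action of a finitely generated group $\Gamma<\SL_n(\mathbb{C})$ on a product $X_1\times X_2$ of a symmetric space and finitely many Euclidean buildings. The buildings are chosen so that an element fixing a vertex of $X_2$ has a characteristic polynomial with algebraic integer coefficients. The factor $X_1$ accounts for all Galois conjugates of these coefficients. Douba deduces that unipotent-free subgroups of $\Gamma$ act properly on $X_1\times X_2$. The constant $D$ in Theorem~\ref{main} is the dimension of this space.

If the action were metrically proper, Corollary~\ref{compact} would follow at once. But the buildings are in general locally infinite, and, as is pointed out in \cite{Dou}, properness is then a weaker condition. It concerns the elements that move a point very little, while asymptotic dimension depends on all elements that move a point a bounded amount. We pass from the first set of elements to the second by means of the next theorem. Given an isometric action of $\Gamma$ on a metric space $X$, a point $x\in X$, and $\epsilon>0$, write
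\[
\Gamma_\epsilon(x)=\langle\,\gamma\in\Gamma \,:\, d(x,\gamma x)<\epsilon\,\rangle .
\]

\begin{theorem}\label{cat0}
Let a countable group $\Gamma$ act by isometries on a complete $\CAT(0)$ space $X$. Then for every $\epsilon>0$,
\[
\asdim\Gamma\le \asdim X+\sup_{x\in X}\,\asdim\Gamma_\epsilon(x).
\]
\end{theorem}

Some geometric hypothesis on $X$ is needed. Indeed, any group acts on itself with the metric in which all nonzero distances equal $1$, and for that action and $\epsilon=1$ the right-hand side vanishes. For complexes, the groups $\Gamma_\epsilon(x)$ can be replaced with vertex stabilizers.

\begin{corollary}\label{complex}
Let a countable group $\Gamma$ act by cellular isometries on a $\CAT(0)$ polyhedral complex $X$ with finitely many shapes. Then
\[
\asdim\Gamma\le\asdim X+\sup_v\,\asdim\Gamma_v,
\]
where $\Gamma_v$ ranges over the vertex stabilizers.
\end{corollary}

The term $\asdim X$ is at most $\dim X$ when $X$ is a Euclidean building \cite{LS,DySc} or a finite-dimensional $\CAT(0)$ cube complex \cite{Wri}, whether or not $X$ is locally finite.

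For trees, a bound of this form is due to Bell--Dranishnikov \cite{BD04}, and the case $n=2$ of Theorem~\ref{main} can be derived from their work. Like them, we control the elements of bounded displacement by applying a union theorem repeatedly. Our induction is on the circumradius of a finite subset of $X$, which makes the branching of a tree unnecessary. A related bound for cocompact actions on simply connected complexes appears in \cite{Bel}; we do not use it, and our actions are usually not cocompact.

When the matrix entries are algebraic, the buildings are locally finite and finiteness of the asymptotic dimension is well known; see \cite{Ji}. Without this assumption, Matsnev \cite{Mat} announced a proper action on a $\CAT(0)$ space of finite asymptotic dimension under a hypothesis like (iv), but Douba \cite{Dou} found an error in the proof. Finally, our bound is usually far from sharp, and we do not determine whether the dimensions in (i) and (ii) are equal.

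\subsection*{Organization}
Section~\ref{prelim} fixes notation and states the results that we quote. Section~\ref{lemmas} contains three geometric and three algebraic lemmas, of which Lemma~\ref{coarse} is the main one. The theorems are deduced from them in Section~\ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Asymptotic dimension}
A family of subsets of a metric space is \emph{$r$-disjoint} if any two points lying in distinct members are at distance greater than $r$. Thus $\asdim Y\le k$ means that for each $r>0$ there are $k+1$ families, each $r$-disjoint, that together cover $Y$ and whose members have diameter at most some constant $b(r)$. The empty space satisfies this for every $k\geq 0$. A collection of spaces has asymptotic dimension at most $k$ \emph{uniformly} if one function $b$ serves for all of them. Asymptotic dimension is monotone under coarse embeddings and subadditive under finite products, and $\asdim\mathbb{Z}^k=k$.

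We will use the two union theorems of Bell--Dranishnikov \cite{BD01}.

\begin{theorem}\label{union}
Let $Y$ be a metric space and let $k\ge0$.
\begin{enumerate}[label=(\alph*)]
\item If $Y$ is a finite union of subspaces of asymptotic dimension at most $k$, then $\asdim Y\le k$.
\item Suppose $Y=\bigcup_\alpha F_\alpha$, where the $F_\alpha$ have asymptotic dimension at most $k$ uniformly. Suppose also that for each $r>0$ there is $Y_r\subset Y$ with $\asdim Y_r\le k$ such that the family $\{F_\alpha\smallsetminus Y_r\}_\alpha$ is $r$-disjoint. Then $\asdim Y\le k$.
\end{enumerate}
\end{theorem}

A countable group carries a left-invariant metric with finite balls, and any two such metrics are coarsely equivalent. Its asymptotic dimension is computed in any of them. Such a metric restricts to one of the same kind on each subgroup. Hence the dimension does not increase on passing to a subgroup, and it is unchanged if the subgroup has finite index. The following facts are proved by Dranishnikov--Smith \cite{DrSm}.

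\begin{theorem}\label{groups}
Let $\Gamma$ be a countable group.
\begin{enumerate}[label=(\alph*)]
\item $\asdim\Gamma$ is the supremum of $\asdim\Gamma'$ over the finitely generated subgroups $\Gamma'<\Gamma$.
\item If $N$ is a normal subgroup of $\Gamma$, then $\asdim\Gamma\le\asdim N+\asdim(\Gamma/N)$.
\item If $\Gamma$ is finitely generated and nilpotent, then $\asdim\Gamma$ equals the Hirsch length of $\Gamma$.
\end{enumerate}
\end{theorem}

Suppose $\Gamma$ acts by isometries on a metric space $X$ with basepoint $o$. The sets
\[
W_R(o)=\{\gamma\in\Gamma \,:\, d(o,\gamma o)\le R\},\qquad R>0,
\]
are the \emph{coarse stabilizers} of $o$. We regard them as metric subspaces of $\Gamma$. The action is \emph{metrically proper} if they are all finite; in that case the orbit map is a coarse embedding and $\asdim\Gamma\le\asdim X$. For general actions there is the Hurewicz-type theorem of \cite{BD06}.

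\begin{theorem}\label{hurewicz}
Let a finitely generated group $\Gamma$ act by isometries on a metric space $X$ with basepoint $o$. If $\asdim W_R(o)\le k$ for all $R>0$, then $\asdim\Gamma\le\asdim X+k$.
\end{theorem}

\subsection{Complete $\CAT(0)$ spaces}
Our reference is \cite{BH}. Let $X$ be a complete $\CAT(0)$ space. If $(y_t)_{0\le t\le1}$ is a geodesic of constant speed and $p\in X$, then
\begin{equation}\label{convex}
d(y_t,p)^2\le(1-t)\,d(y_0,p)^2+t\,d(y_1,p)^2-t(1-t)\,d(y_0,y_1)^2 .
\end{equation}
For a nonempty finite set $P\subset X$, put
\[
f_P(y)=\max_{p\in P}d(y,p)^2 .
\]
This function attains its minimum at a unique point $c(P)$, the \emph{circumcenter} of $P$ \cite[Prop.~II.2.7]{BH}. The minimum value is $\rad(P)^2$, where $\rad(P)$ is the \emph{circumradius}. For any isometry $s$ we have $c(sP)=s\,c(P)$ and $\rad(sP)=\rad(P)$.

In a \emph{polyhedral complex}, the cells are compact convex Euclidean polyhedra, any two of which are disjoint or meet in a common face, and the metric is the induced length metric. The complex has \emph{finitely many shapes} if its cells fall into finitely many isometry classes. It is then finite-dimensional and complete \cite[Chap.~I.7]{BH}. We do not assume local finiteness.

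\subsection{Symmetric spaces and buildings}\label{buildings}
Let $n\ge2$. The symmetric space $\SL_n(\mathbb{C})/\mathrm{SU}(n)$ has asymptotic dimension equal to its dimension $n^2-1$ \cite{CG}.

Let $E$ be a field with a discrete valuation $\nu$ and valuation ring $\mathcal{O}_\nu$. The homothety classes of $\mathcal{O}_\nu$-lattices in $E^n$ are the vertices of a Euclidean building $B_\nu$ \cite[Sections~6.9 and~11.2]{AB}. This is a $\CAT(0)$ simplicial complex with finitely many shapes, on which $\SL_n(E)$ acts by cellular isometries. Whatever the residue field, $\asdim B_\nu\le n-1$ \cite{LS,DySc}. An element of $\SL_n(E)$ that fixes the class of a lattice preserves the lattice itself, since its determinant is $1$. The coefficients of its characteristic polynomial then lie in $\mathcal{O}_\nu$.

A subgroup of $\SL_n(E)$ is \emph{unipotent} if $(g-1)^n=0$ for each of its elements $g$. By Kolchin's theorem, such a subgroup is conjugate to a group of upper unitriangular matrices, and hence is nilpotent. We will also use the theorem of Schur, valid in every characteristic, that a finitely generated linear group all of whose elements have finite order is finite. Both results can be found in \cite{Weh}.

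\section{Lemmata}\label{lemmas}

We first record how the circumradius grows when a set is joined with one of its translates. This is a quantitative form of the uniqueness of circumcenters.

\begin{lemma}\label{radius}
Let $X$ be a complete $\CAT(0)$ space, let $P\subset X$ be nonempty and finite, and let $c=c(P)$. For every isometry $s$ of $X$,
\[
\rad(P\cup sP)^2\ge\rad(P)^2+\tfrac14\,d(c,sc)^2 .
\]
\end{lemma}

\begin{proof}
Let $y\in X$ and let $(y_t)$ be the geodesic from $c$ to $y$. Taking the maximum of \eqref{convex} over $p\in P$ gives
\[
f_P(c)\le f_P(y_t)\le(1-t)f_P(c)+tf_P(y)-t(1-t)\,d(c,y)^2 .
\]
Subtract $f_P(c)$, divide by $t$, and let $t\to0$ to obtain
\[
f_P(y)\ge\rad(P)^2+d(c,y)^2 .
\]
In the same way, $f_{sP}(y)\ge\rad(P)^2+d(sc,y)^2$. At least one of $d(c,y)$ and $d(sc,y)$ is at least $\frac12d(c,sc)$. Since $f_{P\cup sP}=\max(f_P,f_{sP})$ and $y$ was arbitrary, the lemma follows.
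\end{proof}

The next lemma says that, as far as asymptotic dimension is concerned, coarse stabilizers are no larger than the groups $\Gamma_\epsilon(x)$. The essential point is that the bound does not depend on $R$.

\begin{lemma}\label{coarse}
Let a countable group $\Gamma$ act by isometries on a complete $\CAT(0)$ space $X$. Suppose there are $\epsilon>0$ and $k\ge0$ with $\asdim\Gamma_\epsilon(x)\le k$ for all $x\in X$. Then $\asdim W_R(o)\le k$ for all $o\in X$ and $R>0$.
\end{lemma}

\begin{proof}
Fix $o$, $R$, and a left-invariant metric $d_\Gamma$ on $\Gamma$ with finite balls. For a nonempty finite set $P\subset X$, define
\[
W(P)=\{\gamma\in\Gamma \,:\, d(o,\gamma p)\le R\text{ for all }p\in P\}.
\]
Then $W(\{o\})=W_R(o)$, and for $\gamma,s\in\Gamma$ we have
\begin{equation}\label{overlap}
\gamma\in W(P)\ \text{ and }\ \gamma s\in W(P)\quad\Longleftrightarrow\quad\gamma\in W(P\cup sP).
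\end{equation}
We prove the following statement by induction on the integer $j\ge0$:
\begin{equation}\label{claim}
\text{if }\ \rad(P)^2>R^2-j\epsilon^2/4,\ \text{ then }\ \asdim W(P)\le k .
\end{equation}
Taking $P=\{o\}$ and $j>4R^2/\epsilon^2$ will then prove the lemma.

If $\gamma\in W(P)$, then $P$ lies in the closed ball of radius $R$ about $\gamma^{-1}o$, so $\rad(P)\le R$. Hence for $j=0$ the set $W(P)$ in \eqref{claim} is empty.

Now let $j\ge1$, assume \eqref{claim} for $j-1$, and let $P$ satisfy $\rad(P)^2>R^2-j\epsilon^2/4$. Put $c=c(P)$ and $H=\Gamma_\epsilon(c)$. We apply Theorem~\ref{union}(b) to the partition of $W(P)$ into the sets
\[
F_\alpha=W(P)\cap\alpha,\qquad\alpha\in\Gamma/H,
\]
where $\alpha$ runs over the left cosets of $H$. By left invariance, each $F_\alpha$ is isometric to a subspace of $H$. As $\asdim H\le k$, the $F_\alpha$ have asymptotic dimension at most $k$ uniformly.

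Given $r>0$, let $S_r$ be the finite set of elements $s\in\Gamma\smallsetminus H$ with $d_\Gamma(1,s)\le r$, and put
\[
Y_r=\bigcup_{s\in S_r}W(P\cup sP)\subset W(P).
\]
An element $s\in S_r$ does not lie in $H$, so $d(c,sc)\ge\epsilon$. By Lemma~\ref{radius},
\[
\rad(P\cup sP)^2\ge\rad(P)^2+\epsilon^2/4>R^2-(j-1)\epsilon^2/4 .
\]
The induction hypothesis gives $\asdim W(P\cup sP)\le k$ for each $s\in S_r$. Therefore $\asdim Y_r\le k$ by Theorem~\ref{union}(a).

It remains to check that the sets $F_\alpha\smallsetminus Y_r$ are $r$-disjoint. Suppose $\gamma\in F_\alpha$ and $\gamma'\in F_{\alpha'}$, where $\alpha\ne\alpha'$ and $d_\Gamma(\gamma,\gamma')\le r$. Then $s=\gamma^{-1}\gamma'$ belongs to $S_r$. Both $\gamma$ and $\gamma s$ lie in $W(P)$, so $\gamma\in W(P\cup sP)\subset Y_r$ by \eqref{overlap}. This proves $r$-disjointness, and Theorem~\ref{union}(b) yields $\asdim W(P)\le k$.
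\end{proof}

To apply Lemma~\ref{coarse} to a complex, we need one $\epsilon$ that works at all points. The following standard observation is a uniform version of a step in the proof of \cite[Theorem~1.1(i)]{Dou}.

\begin{lemma}\label{small}
Let $X$ be a connected polyhedral complex with finitely many shapes. There is $\epsilon>0$ such that, for every group $\Gamma$ acting on $X$ by cellular isometries and every $x\in X$, the group $\Gamma_\epsilon(x)$ stabilizes a cell of $X$.
\end{lemma}

\begin{proof}
For each vertex $b$ of the barycentric subdivision $X'$, let $\lambda_b\colon X\to[0,1]$ be the corresponding barycentric coordinate. It is affine on each simplex of $X'$, and these simplices have finitely many shapes. As the metric on $X$ is a length metric, there is $C>0$ such that every $\lambda_b$ is $C$-Lipschitz. Put $\epsilon=1/(C(1+\dim X))$.

Given $x\in X$, choose $b$ with $\lambda_b(x)\ge1/(1+\dim X)$. If $d(x,\gamma x)<\epsilon$, then $\lambda_b(\gamma x)>0$. Also $\lambda_{\gamma b}(\gamma x)=\lambda_b(x)>0$. Thus $b$ and $\gamma b$ are vertices of one simplex of $X'$. They are barycenters of cells of the same dimension, so $\gamma b=b$. Hence $\Gamma_\epsilon(x)$ stabilizes the cell with barycenter $b$.
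\end{proof}

We turn to the algebra. For the next two lemmas, let $A$ be a finitely generated integral domain and let $E$ be its field of fractions. Call an element of $E$ \emph{integral} if it is integral over the prime ring of $E$, which is $\mathbb{Z}$ or $\mathbb{F}_p$. The first lemma is essentially \cite[Prop.~1.2]{AS}. We give the short proof because we need it in all characteristics.

\begin{lemma}\label{valuations}
There are discrete valuations $\nu_1,\dots,\nu_m$ on $E$, for some $m\ge0$, such that every $a\in A$ with $\nu_i(a)\ge0$ for all $i$ is integral.
\end{lemma}

\begin{proof}
Apply Noether normalization over the prime field, and clear denominators if the characteristic is zero. We obtain algebraically independent elements $t_1,\dots,t_q\in E$ such that every element of $A$ is integral over a ring $A_0$ of the form
\[
\mathbb{F}_p[t_1,\dots,t_q]\qquad\text{or}\qquad\mathbb{Z}[1/N][t_1,\dots,t_q].
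\]
The field $E$ is a finite extension of the field of fractions $E_0$ of $A_0$. Let $\Sigma$ be the following finite set of discrete valuations on $E_0$: the negative of the total degree, if $q>0$; and, in characteristic zero, the Gauss extension of the $\ell$-adic valuation for each prime $\ell$ dividing $N$. The intersection $A_0\cap\bigcap_{\nu\in\Sigma}\mathcal{O}_\nu$ is the prime ring.

Each $\nu\in\Sigma$ has finitely many extensions to $E$. They are discrete, and the intersection of their valuation rings is the integral closure of $\mathcal{O}_\nu$ in $E$. Let $\nu_1,\dots,\nu_m$ be all of these extensions, for all $\nu\in\Sigma$. If $a\in A$ satisfies $\nu_i(a)\ge0$ for all $i$, then $a$ is integral over $A_0$ and over each $\mathcal{O}_\nu$. These rings are integrally closed with field of fractions $E_0$, so each contains the coefficients of the minimal polynomial of $a$ over $E_0$. Those coefficients therefore lie in the prime ring.
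\end{proof}

If $E$ has characteristic zero, let $F$ be the algebraic closure of $\mathbb{Q}$ in $E$. It is a number field because $E$ is finitely generated, and we put $e=[F:\mathbb{Q}]$. In positive characteristic, put $e=0$. The next lemma is the discreteness argument of \cite{AS,Dou}, in a form that allows unipotent elements.

\begin{lemma}\label{integral}
Let $H<\SL_n(E)$ be a subgroup such that the characteristic polynomial of each element of $H$ has integral coefficients. Then $H$ has a unipotent normal subgroup $H_u$ with
\[
\asdim(H/H_u)\le e(n^2-1).
\]
\end{lemma}

\begin{proof}
In positive characteristic, all eigenvalues of elements of $H$ are algebraic over $\mathbb{F}_p$, and so are roots of unity. Each element of $H$ thus has a unipotent power, and hence has finite order. By Schur's theorem, $H$ is locally finite. So $\asdim H=0$ by Theorem~\ref{groups}(a), and we take $H_u$ to be trivial.

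Suppose now that the characteristic is zero. Let $M$ be the direct sum of the factors of a composition series of the $H$-module $E^n$. The kernel $H_u$ of the action of $H$ on $M$ is unipotent. Choosing a basis of $M$, we identify $H/H_u$ with a subgroup $\overline H<\SL_n(E)$. Passing from $H$ to $\overline H$ does not change characteristic polynomials, so the traces of the elements of $\overline H$ lie in the ring of integers $\mathcal{O}_F$ of $F$.

Let $\mathcal{B}$ be the $E$-algebra spanned by $\overline H$. We claim that the form $(x,y)\mapsto\tr(xy)$ is nondegenerate on $\mathcal{B}$. Its kernel is a two-sided ideal. Every $x$ in this ideal satisfies $\tr(x^j)=0$ for all $j\ge1$, and so is nilpotent. The ideal therefore lies in the Jacobson radical of $\mathcal{B}$, which is zero because $M$ is a faithful semisimple $\mathcal{B}$-module. This proves the claim. Consequently, if $h_1,\dots,h_l\in\overline H$ form a basis of $\mathcal{B}$, then the map
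\begin{equation}\label{traces}
\overline H\to\mathcal{O}_F^{\,l},\qquad h\mapsto\big(\tr(hh_1),\dots,\tr(hh_l)\big),
\end{equation}
is injective.

Since $E$ is finitely generated, the $e$ embeddings of $F$ in $\mathbb{C}$ extend to embeddings $\sigma_1,\dots,\sigma_e$ of $E$ in $\mathbb{C}$. Through them, $\overline H$ acts by isometries on
\[
X_1=\big(\SL_n(\mathbb{C})/\mathrm{SU}(n)\big)^e .
\]
Let $h$ range over a coarse stabilizer for this action. Then the matrices $\sigma_j(h)$ remain bounded, and hence so do the numbers $\sigma_j(\tr(hh_i))$. Only finitely many elements of $\mathcal{O}_F$ have all their conjugates in a given bounded subset of $\mathbb{C}$. By injectivity of \eqref{traces}, the coarse stabilizer is finite. The action is thus metrically proper, and $\asdim\overline H\le\asdim X_1\le e(n^2-1)$.
\end{proof}

The last lemma is classical. It converts a bound on abelian subgroups into a bound on nilpotent ones.

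\begin{lemma}\label{nilpotent}
Let $U$ be a countable nilpotent group whose free abelian subgroups have rank at most $r$. Then each finitely generated subgroup of $U$ has Hirsch length at most $r(r+1)/2$, and $\asdim U\le r(r+1)/2$.
\end{lemma}

\begin{proof}
The second assertion follows from the first by Theorem~\ref{groups}(a) and (c). For the first, we may assume that $U$ is finitely generated and, after passing to a subgroup of finite index, torsion-free. A maximal abelian normal subgroup $Z$ of $U$ is its own centralizer, and $Z\cong\mathbb{Z}^k$ with $k\le r$. Conjugation embeds $U/Z$ in $\GL_k(\mathbb{Z})$, and the image is unipotent because $U$ is nilpotent. Hence $U/Z$ has Hirsch length at most $k(k-1)/2$, and $U$ has Hirsch length at most $k(k+1)/2$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{rings}, and \ref{cat0}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{cat0}]
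We may assume that $k=\sup_x\asdim\Gamma_\epsilon(x)$ is finite. Let $\Gamma'<\Gamma$ be finitely generated, and fix $o\in X$. The coarse stabilizers of $o$ in $\Gamma'$ are subspaces of those in $\Gamma$, so by Lemma~\ref{coarse} they have asymptotic dimension at most $k$. Theorem~\ref{hurewicz} gives $\asdim\Gamma'\le\asdim X+k$. The same bound holds for $\Gamma$ by Theorem~\ref{groups}(a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{complex}]
Take $\epsilon$ as in Lemma~\ref{small}. Each group $\Gamma_\epsilon(x)$ stabilizes a cell, and so has a subgroup of finite index that fixes a vertex $v$ of that cell. Thus $\asdim\Gamma_\epsilon(x)\le\asdim\Gamma_v$, and Theorem~\ref{cat0} applies.
\end{proof}

Theorems~\ref{main} and~\ref{rings} both come from the following statement, in which the representation need not be faithful.

\begin{proposition}\label{reduction}
Let $A$ be a finitely generated integral domain and let $n\ge2$. There is a constant $D=D(n,A)<\infty$ such that, for every countable group $\Gamma$ and every homomorphism $\rho\colon\Gamma\to\SL_n(A)$,
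\[
\asdim\Gamma\le D+\sup\{\asdim U \,:\, U<\Gamma\text{ and }\rho(U)\text{ is unipotent}\}.
\]
\end{proposition}

\begin{proof}
Denote the supremum by $k$. Let $\nu_1,\dots,\nu_m$ be given by Lemma~\ref{valuations}, and let $e$ be as in Lemma~\ref{integral}. We show that one can take
\[
D=m(n-1)+e(n^2-1).
\]
Through $\rho$, the group $\Gamma$ acts by cellular isometries on
\[
X_2=B_{\nu_1}\times\dots\times B_{\nu_m},
\]
which is a point if $m=0$. This is a $\CAT(0)$ polyhedral complex with finitely many shapes, and $\asdim X_2\le m(n-1)$.

Let $v$ be a vertex of $X_2$ and put $H=\rho(\Gamma_v)$. An element of $H$ fixes a vertex of each $B_{\nu_i}$. By Section~\ref{buildings}, the coefficients of its characteristic polynomial lie in each $\mathcal{O}_{\nu_i}$. They also lie in $A$, so they are integral by Lemma~\ref{valuations}. Let $H_u$ be the normal subgroup of $H$ given by Lemma~\ref{integral}, and let $U$ be its preimage in $\Gamma_v$. Then $\rho(U)$ is unipotent and $\Gamma_v/U\cong H/H_u$. By Theorem~\ref{groups}(b),
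\[
\asdim\Gamma_v\le\asdim U+\asdim(H/H_u)\le k+e(n^2-1).
\]
This bound is independent of $v$, so Corollary~\ref{complex} gives $\asdim\Gamma\le D+k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $n=1$ is trivial, so let $n\ge2$. The entries of a finite generating set of $\Gamma$ generate a ring $A$ with $\Gamma<\SL_n(A)$. For any finitely generated ring $A$ with this property, apply Proposition~\ref{reduction} to the inclusion. A unipotent subgroup $U<\Gamma$ is nilpotent, so $\asdim U\le u(\Gamma)$ by Theorem~\ref{groups}(a) and (c). This proves the inequality
\[
\asdim\Gamma\le D(n,A)+u(\Gamma),
\]
and with it the implication (iv)$\Rightarrow$(i).

Asymptotic dimension and virtual cohomological dimension do not increase on passing to subgroups, and both take the value $k$ on $\mathbb{Z}^k$. Hence each of (i) and (ii) implies (iii). Lemma~\ref{nilpotent} shows that (iii) implies (iv). Finally, (iv) implies (ii) by the main theorem of \cite{AS}.
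\end{proof}

\begin{proof}[Proof of Theorem \ref{rings}]
As before, the rank of a free abelian subgroup of $\Gamma$ is at most $\asdim\Gamma$. For the converse, suppose that all these ranks are at most $r$.

First let $\Gamma<\GL_n(R)$. Using the embedding $g\mapsto\mathrm{diag}(g,\det g^{-1})$ and increasing $n$ by one, we may assume that $\Gamma<\SL_n(R)$ with $n\ge2$. Since $\Gamma$ is finitely generated, we may also assume that $R$ is a nonzero finitely generated ring. Then $R$ is Noetherian. It has finitely many minimal primes $\mathfrak{p}_1,\dots,\mathfrak{p}_l$, and their intersection $\mathfrak{n}$ satisfies $\mathfrak{n}^c=0$ for some $c\ge1$. Let $\rho_i\colon\Gamma\to\SL_n(R/\mathfrak{p}_i)$ be the reduction map.

Apply Proposition~\ref{reduction} to $\rho_1$. Then apply it to the restriction of $\rho_2$ to each subgroup whose image under $\rho_1$ is unipotent, and continue in this way. After $l$ steps we obtain
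\begin{equation}\label{iterate}
\asdim\Gamma\le\sum_{i=1}^lD(n,R/\mathfrak{p}_i)+\sup_U\,\asdim U,
\end{equation}
where $U$ ranges over the subgroups of $\Gamma$ such that $\rho_i(U)$ is unipotent for every $i$.

Each such $U$ is nilpotent. To see this, let $\mathfrak{a}$ be the $R$-span of the matrices $g-1$ for $g\in U$; it is closed under multiplication. By Kolchin's theorem, a product of $n$ elements of $\mathfrak{a}$ vanishes modulo every $\mathfrak{p}_i$, and so has entries in $\mathfrak{n}$. Thus $\mathfrak{a}^{nc}=0$. The $j$th term of the lower central series of $U$ lies in $1+\mathfrak{a}^j$, so $U$ is indeed nilpotent. By Lemma~\ref{nilpotent}, the supremum in \eqref{iterate} is at most $r(r+1)/2$, and $\asdim\Gamma$ is finite.

Now let $\Gamma$ be a subgroup of a Lie group $G$ with finitely many components. After passing to a subgroup of finite index, we may assume that $G$ is connected, so that the kernel of the adjoint representation is central. Since $\Gamma$ is finitely generated, the adjoint representation gives a homomorphism $\rho\colon\Gamma\to\SL_n(A)$ with central kernel, for some $n\ge2$ and some finitely generated ring $A\subset\mathbb{R}$. If $\rho(U)$ is unipotent, then $U$ is a central extension of a nilpotent group, and hence is nilpotent. Proposition~\ref{reduction} and Lemma~\ref{nilpotent} now give $\asdim\Gamma\le D(n,A)+r(r+1)/2$.
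\end{proof}

\end{document}
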